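# Semistability at infinity for convergence groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is a long-standing conjecture that every finitely presented group is semistable at infinity. For groups acting with convergence dynamics, the known general results rest on geometric finiteness of the action. We remove that hypothesis. We show that a torsion-free, finitely presented, non-elementary convergence group with Property A is semistable unless it splits over a subgroup having a fixed point. Nothing is assumed about its parabolic subgroups. When point stabilizers are virtually polycyclic, there is no exception.

It follows that a finitely presented group $G$ is semistable, and that $H^2(G;\mathbb ZG)$ is free abelian, whenever $G$ is:

- the fundamental group of a complete manifold of pinched negative curvature;
- a discrete group of isometries of a rank one symmetric space; or
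- a Borel transverse subgroup of $\mathrm{SL}_d(\mathbb R)$.

The proof converts a failure of semistability into an invariant measure on area-minimizing cuts of the Cayley complex.

## 1. Introduction

Let $G$ be a finitely presented group with Cayley 2-complex $X$. One calls $G$ *semistable* if any two proper rays that determine the same end of $X$ are properly homotopic. This is the condition that makes the fundamental group at infinity independent of the base ray. It also implies that $H^2(G;\mathbb ZG)$ is free abelian [GM]. Both properties are conjectured to hold for every finitely presented group; [Mi2] surveys the known cases. We consider three parts of that problem.

**Question 1:** *Is every finitely presented discrete group of isometries of a hyperbolic space $\mathbb H^n$, or of a simply connected complete manifold of pinched negative curvature, semistable?*

**Question 2:** *What can be said about a group that acts on a compact space as a convergence group, if the action is not geometrically finite?*

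**Question 3:** *What would a linear counterexample to the conjecture have to look like?*

We begin with the second of these, since our answer to the first is deduced from it.

**Concerning Question 2**

Hyperbolic groups are semistable, by work of Bestvina and Mess [BM] together with the cut point theorem of Bowditch [Bo2] and Swarup [Sw]. For relatively hyperbolic groups there is the following.

**Theorem 1.1** (Mihalik–Swenson [MS]). *Let $G$ be a one-ended finitely presented group, hyperbolic relative to a finite collection of one-ended finitely generated subgroups. If the Bowditch boundary has no cut point, then $G$ is semistable.*

Hruska and Ruane [HRu] and Haulmark and Mihalik [HM] went on to treat boundaries with cut points, under hypotheses on the peripheral subgroups. All of these arguments use a hyperbolic space on which the action is cocompact away from cusps, and local connectedness of its boundary. Neither is available for a general convergence action.

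Call a subgroup of a torsion-free convergence group *elementary* if it fixes a point. Call a group *exact* if it has Property A. Finitely generated linear groups are exact [GHW], as are groups of finite asymptotic dimension [HR]. Our main theorem is:

**Theorem 1.2.** *Let $G$ be a torsion-free, finitely presented, exact group that acts as a non-elementary convergence group on a compact metrizable space. If $G$ does not split over an elementary subgroup, then $G$ is semistable.*

**Remark 1.** The parabolic subgroups here may be infinitely generated, and they may fall into infinitely many conjugacy classes. The theorem applies, for instance, to the action on a non-trivial Floyd boundary [Ka]. It does not contain Theorem 1.1, which allows torsion, non-exact groups and splittings over loxodromic subgroups.

**Concerning Question 1**

A geometrically finite group is hyperbolic relative to virtually nilpotent subgroups, so it is covered by the work just described. In $\mathbb H^3$, a finitely generated discrete group is isomorphic to a geometrically finite one. Higher dimensions are different. For example, cocompact lattices in $\mathrm{PU}(n,1)$, $n\ge3$, can contain finitely presented subgroups that are not of type $F_n$ [LP]. We prove:

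**Theorem 1.3.** *Let $G$ be a virtually torsion-free, finitely presented, exact convergence group in which every point stabilizer is virtually polycyclic. Then $G$ is semistable.*

A discrete subgroup of $\mathrm{SL}_d(\mathbb R)$ is *Borel transverse* if all ratios of consecutive singular values tend to infinity on it, and any two of its limit flags are in general position.

**Corollary 1.4.** *A finitely presented group $G$ is semistable, and $H^2(G;\mathbb ZG)$ is free abelian, in each of these cases:*

1. *$G$ is the fundamental group of a complete Riemannian manifold with curvature between two negative constants;*
2. *$G$ is a discrete group of isometries of a real, complex, quaternionic or octonionic hyperbolic space;*
3. *$G$ is a Borel transverse subgroup of $\mathrm{SL}_d(\mathbb R)$.*

**Concerning Question 3**

Our tool is a *wall system*, defined in §2.3. Roughly, this is a $G$-invariant measure on connected area-minimizing cuts of $X$ whose orbit equivalence relation is hyperfinite.

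**Proposition 1.5.** *Let $G$ be torsion-free, finitely presented, one-ended and exact, and let $Z$ be a non-empty compact metrizable $G$-space. If $G$ is not semistable, then $G$ has a wall system $\Omega$ with an equivariant measurable map $\xi:\Omega\to Z$.*

**Theorem 1.6.** *Let $G$ be torsion-free, finitely presented, one-ended and non-amenable. Assume that $G$ is not virtually a surface group and does not split over $\mathbb Z$. Then in any wall system for $G$ almost every wall is one-ended, and the pairs of walls that share infinitely many edges have positive measure.*

Convergence dynamics enter only to dispose of this last situation. We have not been able to dispose of it for all linear groups, and the conjecture remains open for them.

**Layout**

Section 2 collects definitions and the results we quote. In §3 we prove Proposition 1.5, by minimizing cuts in covering spaces and passing to a limit in the manner of Benjamini and Schramm [BS]. Section 4 draws consequences from hyperfiniteness. Two-ended and one-ended walls are treated in §5 and §6, which gives Theorem 1.6. The proof of Theorem 1.2 occupies §7 and §8. In §9 we deduce Theorem 1.3 and Corollary 1.4.

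## 2. Definitions and Background

Until §9, $G$ is torsion-free, finitely presented and one-ended.

### 2.1. Ends, cuts and splittings

Let $S\cup\{1\}$ be a ball in a word metric on $G$, with $1\notin S$. Let $X$ have vertex set $G$, an edge $\{x,xs\}$ for each $x\in G$ and $s\in S$, and a triangle for every three mutually adjacent vertices. We take the ball so large that $X$ is simply connected; any larger ball also works. The left action of $G$ on $X$ is free.

Let $B_r$ be the ball of radius $r$ about $1$ in $X^{(1)}$. Let $U_r$ be the infinite component of the subcomplex spanned by $G-B_r$. Take base points along a fixed geodesic ray from $1$. Then $G$ is semistable if and only if, for every $m$, the images of $\pi_1(U_n)\to\pi_1(U_m)$ are eventually constant [Ge, Ch. 16].

For $E\subseteq G$, let $\partial E$ be the set of edges having exactly one endpoint in $E$. The *sides* of $E$ are $E$ and $G-E$. A set of edges is a *cocycle* if it contains zero or two edges of every triangle. Since $X$ is simply connected, every cocycle has the form $\partial E$. Since $X$ is one-ended, a finite cocycle is $\partial F$ with $F$ finite.

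We regard a set of edges as a graph, in which two edges are adjacent when they lie in a common triangle. The components of a cocycle are again cocycles. Following Dunwoody [Du], we call them *tracks*.

Three splitting theorems will be used.

**(S1)** [DD, Ch. II]. Let $\varnothing\ne E\subsetneq G$. Suppose that any two translates of $E$ are *nested*, meaning that some side of one is disjoint from some side of the other. Suppose also that each edge lies in $\partial(gE)$ for only finitely many translates $gE$. Then $G$ acts on a tree whose oriented edges are the sides of the translates of $E$. Consequently $G$ splits over a subgroup of the stabilizer of $\partial E$, unless some side of $E$ has pairwise disjoint translates.

**(S2)** [DS]. If $J\backslash X$ has more than one end for an infinite cyclic subgroup $J$, then $G$ splits over $\mathbb Z$ or is virtually a surface group.

**(S3)** (Rips; see [BF, Th. 9.5]). If $G$ acts on an $\mathbb R$-tree without a fixed point and with trivial arc stabilizers, then $G$ splits over a cyclic group or is virtually abelian.

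### 2.2. Convergence groups

Let $Z$ be compact and metrizable, with at least three points. An action on $Z$ is a *convergence action* if every sequence of distinct group elements has a subsequence $(g_n)$, and points $a,b\in Z$, such that $g_n\to a$ locally uniformly on $Z-\{b\}$. In that case $g_n^{-1}\to b$ locally uniformly on $Z-\{a\}$.

We use these facts from [Tu].

- An element of infinite order has one or two fixed points, and its non-zero powers have the same ones.
- If it has two, then any other element of infinite order fixes both or neither.
- A torsion-free convergence group with no fixed point contains a non-abelian free group, and $Z$ is then uncountable.

**Lemma 2.1.** *No non-trivial element fixes two distinct points of one $G$-orbit in $Z$.*

*Proof.* Suppose $k\ne1$ fixes $p$ and $gp\neq p$. Then $gkg^{-1}$ fixes $gp$, so it has the same fixed points as $k$. Hence $g$ interchanges $p$ and $gp$. Thus $g^2$ fixes $p$ and $g$ does not, which is impossible. ∎

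Assume the action is non-elementary. Choose a non-atomic probability measure $\nu$ on $Z$, and a metric $d$ for the weak topology on probability measures. Represent $g\in G$ by $g\nu$ and $a\in Z$ by the point mass at $a$. For $x\in G$ and $u,v\in G\cup Z$ put
$$d_x(u,v)=d(x^{-1}u,\,x^{-1}v).$$
Part (2) below is an inequality of the type introduced by Behrstock [Be].

**Lemma 2.2.**

1. *For fixed $u,v\in G$, $d_x(u,v)\to0$ as $x\to\infty$.*
2. *For each $\delta>0$ there is $R$ such that, if $x,y\in G$ are more than $R$ apart and $u\in G\cup Z$, then $d_x(u,y)<\delta$ or $d_y(u,x)<\delta$.*

*Proof.* Let $g_n,a,b$ be as in the definition. If probability measures $\nu_n$ converge to a measure with no atom at $b$, then $g_n\nu_n\to a$. This gives (1), and it shows that $G\nu\cup Z$ is compact.

If (2) fails, there are counterexamples with $x=1$ and $y=g_n$, where $g_n,a,b$ are as above and $u_n$ converges. Since $g_n\nu\to a$, the limit of $u_n$ is not $a$. It is non-atomic or a point mass, so it has no atom at $a$. Then $g_n^{-1}u_n$ and $g_n^{-1}\nu$ both tend to $b$, a contradiction. ∎

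### 2.3. Wall systems

A *wall* is a set $E\subseteq G$ such that $\partial E$ is a non-empty connected graph and
$$|\partial F\cap\partial E|\le\tfrac12|\partial F|\qquad\text{for every finite }F\subseteq G.\tag{2.1}$$
Thus no finite change of $E$ decreases its boundary. The set $\partial E$ is infinite, for otherwise a finite side of $E$ would violate (2.1). So both sides are infinite. The *ends* of a wall are the ends of the graph $\partial E$.

A *wall system* consists of a non-zero $\sigma$-finite standard measure space $(\Omega,\mu)$, a free measure-preserving action of $G$, and an equivariant measurable family of walls $E_\omega$. Writing $V_\omega$ for the set of endpoints of edges in $\partial E_\omega$, we require:

- **(W1)** $\mu\{\omega:1\in V_\omega\}<\infty$;
- **(W2)** the orbit equivalence relation is hyperfinite.

An invariant subset of positive measure is again a wall system.

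Condition (W2) provides equivariant measurable partitions $\mathcal P_k(\omega)$ of $G$ into finite *cells*. They become coarser as $k$ grows, and every finite set eventually lies in one cell.

Invariance of $\mu$ gives the *mass transport principle* (see [AL]). If $f(\omega,x,y)\geq0$ is invariant under the diagonal action, then
$$\int\sum_y f(\omega,1,y)\,d\mu=\int\sum_x f(\omega,x,1)\,d\mu.$$
We use it most often by averaging over cells. If invariant functions $a,b\ge0$ on $\Omega\times G$ satisfy $\sum_{x\in Q}a(\omega,x)\le\sum_{x\in Q}b(\omega,x)$ for each cell $Q$ of $\mathcal P_k(\omega)$, then $\int a(\omega,1)\,d\mu\le\int b(\omega,1)\,d\mu$.

Exactness is used once. An exact group has a topologically amenable action on a compact metrizable space $Z'$ [HR]. A measure-preserving action with an equivariant map to $Z'$ is amenable, so its orbit relation is hyperfinite modulo null sets [CFW].

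## 3. Minimal cuts in covering spaces

In this section we prove Proposition 1.5. Assume that $G$ is not semistable, and fix $m$ for which the images of $\pi_1(U_n)$ in $\pi_1(U_m)$ do not stabilize.

Let $X'=U_m\cup X^{(1)}$. This is $X$ with finitely many open triangles removed, and $\pi_1(U_m)$ is a free factor of $\pi_1(X')$. So the images $\Pi_n\le\pi_1(X',1)$ of $\pi_1(U_n)$, for $n\ge m$, form a descending chain that does not stabilize.

Let $p:Y_n\to X'$ be the based covering corresponding to $\Pi_n$. The component $\widetilde U_n$ of $p^{-1}(U_n)$ containing the tail of the lifted base ray maps isomorphically to $U_n$.

The loops in a finite subcomplex of $X$ contract in a larger finite subcomplex, and almost all translates of the latter lie in $X'$. This gives:

> $(*)$ For each $R$ there is a finite set $K_R\subseteq G$ with the following property. If $x\notin K_R$, then the subcomplex spanned by $xB_R$ lifts isomorphically to every $Y_n$, through any chosen vertex over $x$.

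Call a set of vertices of $Y_n$ *admissible* if it differs by a finite set from the vertex set of $\widetilde U_n$. Admissible sets have finite edge boundary. Choose an admissible $A_n$ with $|\partial A_n|$ least possible. The next argument resembles the one for isolating cuts in combinatorial optimization [DJ].

**Lemma 3.1.** *We may choose $A_n$ so that $p$ is injective on it. Each edge of $X$ then has at most two lifts in $\partial A_n$.*

*Proof.* Let $A$ be admissible, and let $A'$ consist of those points of $A$ that are the only point of $A$ in their fiber. Then $A'$ is admissible. We define an injection $\partial A'\to\partial A$.

Let $ab$ be an edge with $a\in A'$ and $b\notin A'$. If $b\notin A$, send the edge to itself. Otherwise choose $b'\ne b$ in $A$ with $p(b')=p(b)$, and let $a'b'$ be the lift of $p(ab)$ at $b'$. Since $a'\ne a$, we have $a'\notin A$, and we send $ab$ to $a'b'$.

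Images of the first kind have their $A$-endpoint in $A'$, and those of the second kind have it in $A-A'$. An image of the second kind determines the oriented edge $p(ab)$, and hence $ab$. ∎

**Lemma 3.2.** $|\partial A_n|\to\infty$.

*Proof.* Suppose $|\partial A_n|\le L$ for infinitely many $n$. Only finitely many cocycles of $X$ lie in $B_L$. So there is $R>L+1$ such that each of them is $\partial F$ for some $F\subseteq B_{R-1}$.

Consider one of these values of $n$, and a component $\tau$ of the graph $\partial A_n$. Suppose that $\tau$ has a vertex over a point $x\notin K_R$. By $(*)$, $\tau$ is the lift of a cocycle in $xB_L$, so $\tau=\partial F$ for a finite set $F$ of vertices of $Y_n$. Then $A_n\triangle F$ is admissible with boundary $\partial A_n-\tau$, contrary to minimality.

Thus $\partial A_n$ lies over $K_R$. Choose $r\geq m$ with $K_R\subseteq B_r$, and let $n>r$. The component of $p^{-1}(U_r)$ that contains $\widetilde U_n$ meets $A_n$ and contains no edge of $\partial A_n$. So all its vertices lie in $A_n$. By Lemma 3.1 it maps isomorphically to $U_r$, whence $\Pi_r\le\Pi_n$. This holds for infinitely many $n$, so the chain stabilizes, a contradiction. ∎

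*Proof of Proposition 1.5.* Put $Z''=Z\times Z'$, with $Z'$ as in §2.3, and choose $z_0\in Z''$. Fix a geodesic word for each $g\in G$. For a vertex $y$ of $Y_n$, let $y\cdot g$ be the endpoint of the path from $y$ labeled by that word. Define
$$A_n(y)=\{g: y\cdot g\in A_n\},\qquad \theta_n(y)=\bigl(A_n(y),\,p(y)^{-1}z_0\bigr).$$
Let $\mathcal X=(2^G-\{\varnothing,G\})\times Z''$. It is exhausted by the compact open sets $C_R$ on which the first coordinate neither contains nor misses $B_R$. Let $\mu_n$ be the restriction to $\mathcal X$ of
$$\frac1{|\partial A_n|}\sum_y\delta_{\theta_n(y)}.$$

If $\theta_n(y)\in C_R$, then $y$ is within distance $R$ of an endpoint of an edge of $\partial A_n$. So $\mu_n(C_R)$ is bounded in $n$, and a subsequence converges vaguely to a Radon measure $\mu_\infty$. This measure is non-zero, because
$$\sum_{s\in S}\mu_n\{1\in A,\ s\notin A\}=1.$$

By Lemma 3.1, the number of $y$ with $\theta_n(y)\in C_R$ that lie over a given finite set is bounded in $n$. By Lemma 3.2, these vertices contribute nothing in the limit.

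For $s\in S$, the map $y\mapsto y\cdot s$ is a bijection. If $y$ does not lie over $K_{R+1}$, then $(*)$ shows that $\theta_n(y\cdot s)$ and $s^{-1}\theta_n(y)$ have the same second coordinate, and that their first coordinates agree on $B_R$. Hence $\mu_\infty$ is $G$-invariant. For the same $y$, minimality of $A_n$ gives (2.1) for $A_n(y)$ and every $F\subseteq B_{R-1}$. So $\mu_\infty$-almost every $A$ satisfies (2.1).

Inequality (2.1) passes from $\partial A$ to each of its tracks. Let $\Omega_1$ consist of the triples $(A,z,E)$ for which $(A,z)\in\mathcal X$ and $\partial E$ is a track of $\partial A$. Give it the measure obtained by integrating counting measure on the fibers against $\mu_\infty$. Almost every $E$ is a wall, and (W1) holds because $\mu_\infty$ is Radon.

Let $\Omega$ be the product of $\Omega_1$ with the Bernoulli shift $[0,1]^G$. The action on $\Omega$ is essentially free. The coordinate in $Z'$ gives (W2), and the coordinate in $Z$ gives $\xi$. Discard an invariant null set. ∎

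## 4. Consequences of hyperfiniteness

From now through §8, $G$ is non-amenable and $\Omega$ is a wall system. Fix $h>0$ with $|\partial F|\ge h|F|$ for every finite $F\subseteq G$. Let $\chi_x(\omega)$ be $1$ if $x\in E_\omega$, and $0$ otherwise. By (W1), $\chi_x-\chi_y$ is integrable for all $x,y$.

**Lemma 4.1.**

1. *If $W\subseteq\Omega$ is measurable, then for almost every $\omega\in W$ there are infinitely many $g$ with $g^{-1}\omega\in W$.*
2. *Almost every wall has one or two ends.*

*Proof.* (1) Fix $k$. Whenever $\{g:g^{-1}\omega\in W\}$ has exactly $k$ elements, let each point of $V_\omega$ send unit mass to each of them. The integral of the mass sent from $1$ is finite by (W1). Each recipient receives infinite mass. So recipients occur only on a null set.

(2) The graphs $\partial E_\omega$ are the components of a locally finite graphing on the finite measure space
$$\{(\omega,e):e\in\partial E_\omega\}/G.$$
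The corresponding equivalence relation is measure-preserving and hyperfinite. Almost every component of such a graphing has at most two ends ([Ad]; see also [AL, §8]). ∎

**Lemma 4.2.** *There is no $G$-invariant measurable function $u:\Omega\to\mathbb R$ with $u-\chi_1\in L^2(\Omega)$.*

*Proof.* Suppose there is one. Restrict to the invariant set $\{u<\frac12\}$ or to its complement, whichever has positive measure. In the second case replace each wall by its other side. We may then assume
$$0<\mu\{1\in E_\omega\}<\infty.$$

Let $Q$ be a cell of $\mathcal P_k(\omega)$, and put $F=Q\cap E_\omega$. By (2.1), at least $h|F|/2$ edges of $\partial F$ are not in $\partial E_\omega$. These edges leave $Q$. Averaging over cells gives
$$\tfrac h2\,\mu\{1\in E_\omega\}\le\sum_{s\in S}\mu\{1\in E_\omega,\text{ and $1,s$ lie in different cells of }\mathcal P_k(\omega)\}.$$
The right side tends to $0$ by dominated convergence, a contradiction. ∎

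A *lens* of a wall $E$ is a finite set $F$, contained in one side of $E$, for which equality holds in (2.1).

**Lemma 4.3.**

1. *If a side of a wall $D$ meets a side of a wall $E$ in a finite set $F$, then $F$ is a lens of $D$.*
2. *For each $x\in G$, the set of $\omega$ for which $x$ lies in a lens of $E_\omega$ has finite measure.*

*Proof.* (1) We have $\partial F\subseteq\partial D\cup\partial E$, and by (2.1) each of the two accounts for at most half of $\partial F$.

(2) On finite subsets of one side of $E$, the function $|\partial F|-2|\partial F\cap\partial E|$ is submodular and non-negative. So a finite union of lenses in that side is a lens.

Let $Q$ be a cell of $\mathcal P_k(\omega)$, and let $F$ be the union of the lenses contained in $Q\cap E_\omega$. Then
$$h|F|\le|\partial F|=2|\partial F\cap\partial E_\omega|\le2|S|\,|Q\cap V_\omega|.$$
Average over cells and let $k\to\infty$. The set where $1$ lies in a lens inside $E_\omega$ has measure at most $2|S|h^{-1}\mu\{1\in V_\omega\}$. The other side is treated in the same way. ∎

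## 5. Two-ended walls

**Proposition 5.1.** *If the two-ended walls have positive measure, then $G$ splits over $\mathbb Z$ or is virtually a surface group.*

*Proof.* Identify sets of simplices with cochains modulo $2$, and write $\delta$ for the coboundary. A *half* of a two-ended wall $E$ is an infinite set $\tau\subseteq\partial E$, with infinite complement in $\partial E$, for which $\delta\tau$ is finite. The complement of a half is a half with the same coboundary. Two halves containing the same end differ by a finite set.

There are only countably many finite sets of triangles. So one of them, $z$, is the coboundary of a half of $E_\omega$ for a set of $\omega$ of positive measure. By Lemma 4.1(1), there are a wall $E$ and infinitely many $g$, including $1$, such that $gz=\delta\tau_g$ for a half $\tau_g$ of $E$. We may assume all $\tau_g$ contain the same end. Then $\sigma_g=\tau_1+\tau_g$ is a finite subset of $\partial E$, and
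$$\delta\sigma_g=z+gz.$$
So each of these $g$ fixes the class $[z]\in H^2_c(X;\mathbb Z_2)$.

We claim that $[z]\neq0$. Take $g$ with $gz$ far from $z$. Some component of $\sigma_g$ must reach from $z$ to $gz$. Otherwise the union $\sigma'$ of the components reaching $z$ would have $\delta\sigma'=z$. Then $\tau_1+\sigma'$ would be a half with zero coboundary, contradicting connectedness of $\partial E$. Hence $|\sigma_g|\to\infty$.

Suppose $z=\delta c$ with $c$ finite. Then $\sigma_g+c+gc$ is a finite cocycle, so it equals $\partial F$ for a finite $F$. At least $|\sigma_g|-2|c|$ of its edges are in $\partial E$, and at most $2|c|$ are not. This contradicts (2.1) when $|\sigma_g|>4|c|$, and the claim follows.

We finish with an argument going back to Farrell [Fa]. Choose $g\ne1$ fixing $[z]$, and let $J=\langle g\rangle$. The mapping torus $T_g(X)$ has an exact Wang sequence
$$H^2_c(T_g(X);\mathbb Z_2)\longrightarrow H^2_c(X;\mathbb Z_2)\xrightarrow{\ 1-g^*\ }H^2_c(X;\mathbb Z_2),$$
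so its first term is non-zero. Since $T_g(X)$ is homeomorphic to $(J\backslash X)\times\mathbb R$ (see [GG, §1]), we get $H^1_c(J\backslash X;\mathbb Z_2)\ne0$.

Pull a cocycle representing a non-zero class back to the double cover $\langle g^2\rangle\backslash X$. There it is the coboundary of a set of vertices $f$, because the double cover kills $H^1(J\backslash X;\mathbb Z_2)$. If $f$ or its complement were finite, it would be invariant under the deck involution, and the original class would vanish. So $\langle g^2\rangle\backslash X$ has more than one end, and (S2) applies. ∎

## 6. One-ended walls

Call two one-ended walls $D,E$ *almost disjoint* if $\partial D\cap\partial E$ is finite. Removing that set from $\partial E$ leaves one infinite component and finitely many other edges. The infinite component lies entirely in one side of $D$, and we say that $E$ *lies on* that side. Denote the other side of $D$ by $D^E$. We say that $D$ *separates* two walls if they lie on different sides of $D$.

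**Lemma 6.1.** *If $D,E$ are almost disjoint, then $D^E\cap E^D$ is finite. Hence, if $D,E,E'$ are pairwise almost disjoint and $D$ separates $E$ from $E'$, then $E$ does not separate $D$ from $E'$.*

*Proof.* An edge leaving $D^E\cap E^D$ is either an edge of $\partial E$ with an endpoint in $D^E$, or an edge of $\partial D$ with an endpoint in $E^D$. There are finitely many such edges. The intersection is not cofinite, so by one-endedness of $G$ it is finite.

If both separations in the second statement held, then infinitely many edges of $\partial E'$ would lie in $D^E\cap E^D$. ∎

Now assume that every wall of $\Omega$ is one-ended. For a one-ended wall $E$, define $\sigma_E(\omega)$ whenever $E_\omega$ and $E$ are almost disjoint. Its value is $1$ if $E$ lies on the side $E_\omega$, and $0$ otherwise.

**Lemma 6.2.** *The set where $\sigma_E$ is defined and differs from $\chi_1$ has finite measure.*

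*Proof.* Fix an edge $xy\in\partial E$. It suffices to compare $\sigma_E$ with $\chi_x$. By (W1) we may ignore those $\omega$ with $xy\in\partial E_\omega$.

Put $D=E_\omega$, and suppose $\sigma_E(\omega)\ne\chi_x(\omega)$. Then $x$ and $y$ both lie in $D^E$, and one of them lies in $E^D$. By Lemmas 6.1 and 4.3(1), that vertex is in a lens of $D$. Apply Lemma 4.3(2). ∎

**Proposition 6.3.** *If almost every pair of walls is almost disjoint, then $G$ splits over $\mathbb Z$.*

*Proof.* Choose a wall $E$ of the system for which $\sigma_E$ is defined almost everywhere. By Lemma 6.2,
$$\rho(a,b)=\mu\{\sigma_{aE}\ne\sigma_{bE}\}$$
is a finite left-invariant pseudometric on $G$. It is unbounded. Otherwise the orbit of $\sigma_E$ in the affine Hilbert space $\chi_1+L^2(\Omega)$ would have an invariant circumcenter, contrary to Lemma 4.2.

Consider four translates of $E$. Suppose that walls $D$ and $D'$ divide them into two pairs in different ways. Then each side of $D$ meets each side of $D'$ in an infinite set, so $D$ and $D'$ are not almost disjoint. Thus at most one of the three divisions into pairs occurs with positive measure. This is the four-point condition for $\rho$.

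So $G$ acts on an $\mathbb R$-tree, spanned by an orbit that realizes $\rho$ [Ch, Ch. 2]. There is no fixed point. It remains to examine arc stabilizers.

For an edge $e$, let $\Omega(e)=\{\omega:e\in\partial E_\omega\}$. Given edges $e,e'$, the number $\mu(\Omega(e)\cap g\Omega(e'))^2$ is the measure of the set of pairs of walls that share both $e$ and $ge'$. By hypothesis and dominated convergence, it tends to $0$ as $g\to\infty$. The sets $\Omega(e)$ cover $\Omega$. Therefore
$$\mu(W\cap gW)\to0\quad\text{for every $W$ of finite measure.}\tag{6.1}$$

Every arc has a subarc, of some length $\ell>0$, in the segment between two orbit points $a,b$. If $g$ fixes that subarc pointwise, then
$$\begin{aligned}2\ell&\le\rho(a,gb)+\rho(ga,b)-\rho(a,ga)-\rho(b,gb)\\&=2\int(\sigma_{bE}-\sigma_{aE})(\sigma_{gbE}-\sigma_{gaE})\,d\mu\ \le\ 2\mu(W\cap gW),\end{aligned}$$
where $W=\{\sigma_{aE}\ne\sigma_{bE}\}$. By (6.1), arc stabilizers are finite, and hence trivial. Now apply (S3), recalling that $G$ is one-ended and non-amenable. ∎

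Theorem 1.6 follows from Lemma 4.1(2) and Propositions 5.1 and 6.3.

## 7. Proof of Theorem 1.2: the dynamical part

Let $G$ act on $Z$ as in Theorem 1.2. Then $G$ is non-amenable. It is one-ended by Stallings' theorem, since the trivial subgroup is elementary.

Suppose that $G$ is not semistable. Then it is not virtually a surface group. It does not split over $\mathbb Z$, since cyclic subgroups are elementary. Proposition 1.5 and Theorem 1.6 give a wall system $\Omega$ with these properties:

- there is an equivariant map $\xi:\Omega\to Z$;
- every wall is one-ended;
- the pairs of walls that are not almost disjoint have positive measure.

Let $\Lambda(\omega)\subseteq Z$ be the set of accumulation points of $V_\omega$, in the sense of §2.2. The goal of this section is:

**Proposition 7.1.** *For almost every $\omega$, the set $\Lambda(\omega)$ is a single point.*

The statement is related to the Benjamini–Schramm lemma [BS] and its hyperbolic version [Hu]. The order used in the proof is of the kind found in [BBF].

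*Proof.* By Lemma 2.2(1), adjacent vertices far from $1$ are $d_1$-close. A separation of $\Lambda(\omega)$ would therefore give the wall two ends. So $\Lambda(\omega)$ is connected, and it suffices to show that it has at most one point other than $\xi(\omega)$.

Suppose not. Then for some $\delta>0$ there is a set $W$ of positive measure on which $1\in V_\omega$ and there are $\eta,\eta'\in\Lambda(\omega)$ with $\xi(\omega),\eta,\eta'$ pairwise more than $10\delta$ apart in $d_1$. Take $R$ from Lemma 2.2(2). Since the action is free, we can shrink $W$ so that the set
$$T=T_\omega=\{x:x^{-1}\omega\in W\}$$
always has its points more than $R$ apart.

Let $V^*$ consist of $T$ together with the points of $V_\omega$ at distance more than $R$ from $T$. Its accumulation set is still $\Lambda(\omega)$. Lemma 2.2(2) applies to any point of $T$ and any other point of $V^*$. We write $\xi$ for $\xi(\omega)$.

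*An order.* For $y\in V^*$ put
$$\mathcal A(y)=\{x\in T-\{y\}: d_x(y,\xi)>3\delta\}.$$
For distinct $x,x'\in T$, write $x<x'$ if $d_x(x',\xi)<\delta$. By Lemma 2.2(2), at least one of $x<x'$ and $x'<x$ holds. If $x,x'\in\mathcal A(y)$ and $x<x'$, then $d_x(x',y)>2\delta$, so
$$d_{x'}(x,y)<\delta.\tag{7.1}$$
In particular $x'<x$ fails.

There is no cycle $x<x'<x''<x$ in $\mathcal A(y)$. Indeed, (7.1) would give $d_{x'}(x,x'')>\delta$ and $d_x(x',x'')>\delta$, contrary to Lemma 2.2(2). So $<$ is a linear order on $\mathcal A(y)$. Each $x'$ has only finitely many predecessors $x$, by Lemma 2.2(1) and the inequality $d_x(x',y)>2\delta$.

Define the *parent* $f(y)$ to be the least $x\in\mathcal A(y)$ with $d_x(y,\xi)>4\delta$, if there is one.

*Claim.* Let $x\in T$ and $y\in V^*-\{x\}$, with $d_x(y,\xi)>5\delta$. Then $x=f^k(y)$ for some $k\ge1$, and $d_x(f^{k-1}(y),y)<\delta$.

Put $y_j=f^j(y)$. Suppose that $j=0$, or that $y_j\in\mathcal A(y)$ and $y_j<x$. By (7.1), $d_x(y_j,y)<\delta$, and so $d_x(y_j,\xi)>4\delta$. Hence $y_{j+1}$ exists, and either $y_{j+1}=x$ or $y_{j+1}<x$.

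For $j=0$ we have $y_1\in\mathcal A(y)$ by definition. For $j\ge1$, the inequality $d_{y_{j+1}}(y_j,\xi)>4\delta$ gives $y_j<y_{j+1}$. It follows that $d_{y_j}(y_{j+1},y)>2\delta$, so $d_{y_{j+1}}(y_j,y)<\delta$, and therefore $y_{j+1}\in\mathcal A(y)$.

Thus $y_1<y_2<\cdots$ is increasing in $\mathcal A(y)$ until it reaches $x$. It must do so, because $x$ has finitely many predecessors. This proves the claim.

*Counting children.* By mass transport and (W1), almost surely each $x\in T$ has only finitely many children in $V^*$. Let $\eta,\eta'$ be the limit points attached to $x$. Choose $y\in V^*-\{x\}$, not a child of $x$, with $d_x(y,\eta)<\delta$. The claim produces a child $c\in T$ with $d_x(c,\eta)<2\delta$. The point $\eta'$ produces a different one.

So each point of $T$ has at least two children in $T$ and at most one parent. Mass transport gives $2\mu(W)\le\mu(W)$. This is absurd, since $0<\mu(W)<\infty$. ∎

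## 8. Proof of Theorem 1.2: the combinatorial part

We continue with the same wall system, and show that $G$ splits over an elementary subgroup. That contradiction will prove the theorem.

Write $\Lambda(\omega)=\{\lambda(\omega)\}$ and $\Omega_p=\lambda^{-1}(p)$. Walls with different limit points are almost disjoint.

### 8.1. Classes of walls

Call $\omega$ and $\omega'$ *equivalent* if they have the same limit point $p$ and
$$\sigma_{E_\omega}=\sigma_{E_{\omega'}}\quad\text{almost everywhere on }\Omega-\Omega_p.$$
Two walls sharing infinitely many edges are equivalent. So by Fubini's theorem some class has positive measure.

Replace $\Omega$ by the union of the translates of that class, and recompute the relation. Classes can only merge. We now have a countable set $I$ of classes, each of positive measure, which $G$ permutes transitively. Walls in different classes are almost disjoint.

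Identify $I$ with $G/H$, where $H$ stabilizes one class. Then $H$ fixes a point of $Z$, so it is elementary and $I$ is infinite. By Lemma 4.1(1), $H\ne1$.

**Lemma 8.1.** *If $E,E'$ belong to the class $j$, then $\sigma_E=\sigma_{E'}$ almost everywhere on $\Omega-j$.*

*Proof.* Let $j\subseteq\Omega_p$. Off $\Omega_p$ this is the definition. Let $D$ be a wall in $\Omega_p-j$. Since $D$ is not equivalent to $E$, there is a wall $D'$ outside $\Omega_p$ that separates $D$ from both $E$ and $E'$. By Lemma 6.1, the walls $E$, $E'$ and $D'$ all lie on the same side of $D$. ∎

Denote this common function by $\sigma_j$. For $j,k\ne i$ put
$$\ell_i(j,k)=\mu\{\omega\in i:\sigma_j(\omega)\ne\sigma_k(\omega)\}.$$
This is a pseudometric on $I-\{i\}$. The sets of diameter zero into which it divides $I-\{i\}$ are the *directions at $i$*.

**Lemma 8.2.**

1. $\sum_{i\ne j,k}\ell_i(j,k)<\infty$ *for all* $j,k$.
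2. *If $i,j,k$ are distinct and $\ell_i(j,k)>0$, then $\ell_j(i,k)=0$.*
3. *There are at least two directions at each $i$.*
4. $H\cap gHg^{-1}=1$ *for* $g\notin H$.

*Proof.* (1) This follows from Lemma 6.2.

(2) Suppose both numbers are positive, and fix a wall $E'$ in $k$. By Lemma 8.1 and Fubini's theorem, there are walls $D$ in $i$ and $E$ in $j$ such that $D$ separates $E$ from $E'$, and $E$ separates $D$ from $E'$. This contradicts Lemma 6.1.

(3) Otherwise, by transitivity, there is only one direction at every $i$. Define $u$ on each class $i$ to be $\sigma_j$, for any $j\ne i$. Then $u$ is invariant. By Lemma 6.2, applied to two different classes, $u-\chi_1\in L^2$. This contradicts Lemma 4.2.

(4) Suppose $t\ne1$ stabilizes distinct classes $i,j$. By Lemma 2.1 they lie in the same $\Omega_p$. The set
$$\{\omega\notin\Omega_p:\sigma_i(\omega)\ne\sigma_j(\omega)\}$$
is $t$-invariant and has finite positive measure. But by Lemma 2.1, $\langle t\rangle$ permutes the remaining sets $\Omega_q$ freely. So every $t$-invariant subset of their union has measure $0$ or $\infty$. ∎

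### 8.2. A nested cut

Choose $t\in H-\{1\}$ and enlarge $S$ to a ball containing $t$. From here on, edges and triangles are those of the enlarged complex. Only Lemma 8.2 will be needed. In the arguments of $\ell_i$ we write $x$ for $xH$.

Each vertex $x\notin H$ determines a direction at $H$. Call an edge $xy$ *marked* if $x,y\notin H$ and its *weight* $\ell_H(x,y)$ is positive. Since $\ell_H(x,xs)=\ell_{x^{-1}H}(1,s)$, Lemma 8.2(1) shows:

> The weights of the $H$-orbits of marked edges have finite sum.

Call a triangle *special* if it has a vertex in $H$, or if its vertices have three different directions at $H$.

There are only finitely many $H$-orbits of special triangles. To see this, it is enough to show that the vertices of a triangle have three different directions at no more than one $i$. Suppose they do at $i$, and let $j\neq i$ be a class containing none of them. The direction of $j$ at $i$ differs from those of two of the vertices. By Lemma 8.2(2), these two vertices have the same direction at $j$.

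A triangle that is not special has either no marked edge, or two of equal weight. Divide the marked edges into *chains*, two edges being in the same chain if they are joined by a sequence of such triangles. The weight is constant on a chain, so each chain meets only finitely many $H$-orbits of edges.

We construct a set $E\subseteq G$ satisfying the hypotheses of (S1).

**Case 1: every chain contains an edge of a special triangle.**

Then there are finitely many $H$-orbits of marked edges. Equivalently, for each edge $xy$ there are only finitely many $i$ with $\ell_i(x,y)>0$.

Let $E$ be the union of the cosets in one direction at $H$. The set $\partial E$ consists of marked edges and edges meeting $H$. An edge $xy$ can lie in the boundary of a direction at $i$ only if $i\in\{xH,yH\}$ or $\ell_i(x,y)>0$. So it lies in the boundary of only finitely many translates of $E$.

Two directions at the same class are equal or disjoint. Given directions at $i\neq j$, take the side of the first that omits $j$ and the side of the second that omits $i$. A class $k$ in both would satisfy $\ell_i(j,k)>0$ and $\ell_j(i,k)>0$, contrary to Lemma 8.2(2). So the translates of $E$ are nested.

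**Case 2: some chain $\tau$ contains no edge of a special triangle.**

Then $\tau$ is a track. Choose $E$ with $\partial E=\tau$. The translate $g\tau$ is a chain for the class $gH$. Distinct chains for one class share no edge, and all translates of $\tau$ have the same weight. By Lemma 8.2(1), each edge lies in only finitely many translates.

Draw a track in the usual way, with one point on each of its edges and one segment in each triangle it meets. Disjoint tracks in a simply connected complex determine nested cuts. So it suffices to draw any two translates disjointly. This is clear if they belong to the same class.

Let $\tau_i,\tau_j$ belong to classes $i\ne j$, and let $ab$ be a common edge. If $\ell_i(j,a)>0$, then two applications of Lemma 8.2(2) give $\ell_j(i,a)=0$ and $\ell_i(j,b)=0$. The same holds with $a$ and $b$ interchanged. So exactly one of $\ell_i(j,a)$ and $\ell_i(j,b)$ is positive. Place the point of $\tau_i$ nearer to $a$ than that of $\tau_j$ precisely when $\ell_i(j,a)>0$.

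Consider a triangle $abc$ met by both tracks. If both cut off the corner $a$, they have the same order on $ab$ and $ac$, so their segments are disjoint.

Suppose instead that $\tau_i$ cuts off $a$ and $\tau_j$ cuts off $b$. The segments could cross only if $\ell_i(j,a)=0$, in which case $\ell_j(i,b)=0$. Since $\ell_j(b,c)>0$, we would get $\ell_j(i,c)>0$, and hence $\ell_i(j,c)=0$. Then $\ell_i(a,c)=0$, contradicting the fact that $\tau_i$ crosses $ac$. So the tracks are disjoint, and the translates of $E$ are nested.

### 8.3. The splitting

In both cases $\partial E$ meets only finitely many $H$-orbits of edges. Also, each side of $E$ contains a coset $x\langle t\rangle$ with $x\notin H$. In Case 1 this follows from Lemma 8.2(3). In Case 2 it holds because the edges $\{x,xt\}$ are not marked. In particular $\partial E$ is infinite.

Suppose $g$ preserves $\partial E$. Then some intersection $Hy\cap gHy'$ is infinite, so $H\cap gHg^{-1}\ne1$. By Lemma 8.2(4), $g\in H$.

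Finally, suppose that some side $E'$ of $E$ has pairwise disjoint translates. It contains $x$ and $xt$ for some $x\notin H$. Then $xtx^{-1}E'$ meets $E'$, so it equals $E'$. Hence $xtx^{-1}\in H$, contrary to Lemma 8.2(4).

By (S1), $G$ splits over a subgroup of $H$. Since $H$ is elementary, this completes the proof of Theorem 1.2. ∎

## 9. Groups with polycyclic point stabilizers

The passage from Theorem 1.2 to Theorem 1.3 follows the scheme used by Hruska and Ruane [HRu] for relatively hyperbolic groups. It rests on two results.

**Combination theorem** (Mihalik–Tschantz [MT]). *The fundamental group of a finite graph of groups, with finitely presented semistable vertex groups and finitely generated edge groups, is semistable.*

**Strong accessibility** (Louder–Touikan [LT, Th. 2.9], torsion-free case). *Let $G$ be torsion-free and finitely presented. Let $\mathcal C$ be a family of subgroups, closed under conjugation and passage to subgroups, none of which contains a non-abelian free group. Suppose that each infinite member lies in a unique maximal member, and that infinite maximal members are self-normalizing. Then $G$ has a finite hierarchy of splittings over members of $\mathcal C$, in which each terminal group either belongs to $\mathcal C$ or does not split over a member of $\mathcal C$.*

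*Proof of Theorem 1.3.* Semistability is unchanged on passing to a subgroup of finite index, so assume that $G$ is torsion-free. Let $\mathcal C$ be the family of elementary subgroups. Its members are virtually polycyclic.

If a non-trivial element fixes two points, those points have the same stabilizer (§2.2). So each infinite member of $\mathcal C$ lies in a unique point stabilizer. These stabilizers are self-normalizing by Lemma 2.1. Thus $G$ has a finite hierarchy as above.

All edge groups in the hierarchy are finitely presented. Hence all its vertex groups are finitely presented [GL, §4].

A terminal group in $\mathcal C$ is trivial, two-ended, or virtually has an infinite finitely generated normal subgroup of infinite index. In each case it is semistable, the last by [Mi1]. Any other terminal group is an exact non-elementary convergence group that does not split over an elementary subgroup. It is semistable by Theorem 1.2. Apply the combination theorem at each level of the hierarchy. ∎

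*Proof of Corollary 1.4.* By [GM], it is enough to prove semistability.

(1) The group is torsion-free, and we may assume that the manifold has dimension at least two. It acts as a convergence group on the sphere at infinity of the universal cover. Point stabilizers are finitely generated and virtually nilpotent [Bo1]. The universal cover is Gromov hyperbolic with bounded geometry, so it has finite asymptotic dimension [Ro]. Hence so does $G$, and $G$ is exact [HR]. Theorem 1.3 applies.

(2) By Selberg's lemma, a subgroup of finite index falls under (1).

(3) The group is linear, so it is virtually torsion-free and exact [GHW]. The stabilizer of a full flag is a discrete group of triangular matrices, and is therefore virtually polycyclic [Ra, Ch. III]. If there are at most two limit flags, then $G$ is itself virtually polycyclic. Otherwise $G$ acts as a convergence group on its set of limit flags [KLP], and Theorem 1.3 applies. ∎
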